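# A Short Proof of the Vanishing Viscosity Theorem for Hyperbolic Systems

Claude

*Autonomous unpublished manuscript*

## Contents

1 - Introduction
2 - Parabolic estimates
3 - A diagonalizing frame
4 - Evolution of the components
5 - Wave interactions
6 - Proof of the BV and stability estimates
7 - Propagation speed
8 - Riemann data
9 - The vanishing viscosity limit
10 - Systems in conservation form
References

## 1 - Introduction

Consider the parabolic Cauchy problem
$$u_t+A(u)u_x=\varepsilon\,u_{xx},\qquad u(0,x)=\bar u(x),\tag{1.1}$$
with $x\in\mathbb R$ and $u\in\mathbb R^n$. The matrix $A(u)$ is smooth and *strictly hyperbolic*: its eigenvalues $\lambda_1(u)<\dots<\lambda_n(u)$ are real and simple. When $A=Df$, the formal limit as $\varepsilon\to0$ is the system of conservation laws
$$u_t+f(u)_x=0,\qquad u(0,x)=\bar u(x).\tag{1.2}$$
Glimm [G] solved (1.2) for data of small total variation, under the hypothesis

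**(H)** Every characteristic field is genuinely nonlinear or linearly degenerate.

Uniqueness and $L^1$ stability came later; see [B1], [BG], [BLY] and the book [B2]. Convergence of viscous approximations was first known for scalar equations [K], for some $2\times2$ systems [DP], and for piecewise smooth limits [GX].

The general case of small BV data was settled by Bianchini and Bressan [BiB]. They write $u_x$ as a sum of gradients of travelling waves, chosen on center manifolds, with speeds defined through a cutoff. The resulting source terms are controlled by four functionals: transversal interaction, area, length and energy. Stability requires a second nonlinear decomposition. Uniqueness of the limit requires the construction of a Riemann solver. The later extensions known to me, such as [Ch] and [HJ], keep the travelling wave decomposition. See [B3] for a survey.

We give a shorter proof of their theorem, based on three observations.

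**1 - A linear frame.** Take $\varepsilon=1$. At each fixed time we diagonalize the *operator* $\partial_x-A(u)$. That is, we find a matrix $R$ close to the identity and a diagonal matrix $\Lambda$ such that
$$\partial_x-A(u)=R\,(\partial_x-\Lambda)\,R^{-1}.$$
The frame $R$ comes from a contraction and depends nonlocally on $u(t,\cdot)$. It serves for all solutions of the linearized equation, including $u_x$. The BV bound and the $L^1$ stability thus become one estimate.

**2 - Two-point interactions.** In this frame, all source terms are bounded by bilinear expressions in the waves at two points $x,y$, with weight $e^{-|x-y|}$. These expressions solve scalar parabolic equations in the $(x,y)$ plane. They are estimated by Kato's inequality, with two explicit test functions.

**3 - Scaling.** For Riemann data, the integrability of the source terms implies that the curve $t\mapsto u(t,t\,\cdot)$, $t\ge1$, has finite length in $L^1$. Hence the inviscid limit exists, and no candidate for it has to be constructed.

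The result is the following.

**Theorem 1** (Bianchini–Bressan). *Let $A$ be smooth and strictly hyperbolic on a neighborhood of a compact set $K\subset\mathbb R^n$. There are constants $\delta,C_0,L,L'>0$ with these properties. Whenever*
$$\mathrm{TV}\{\bar u\}<\delta,\qquad \bar u(-\infty)\in K,\tag{1.3}$$
*and $\varepsilon>0$, the problem (1.1) has exactly one global solution $t\mapsto S^\varepsilon_t\bar u$. For all such data $\bar u,\bar v$ and all $s,t\ge0$:*

**BV bounds:**
$$\mathrm{TV}\{S^\varepsilon_t\bar u\}\le C_0\,\mathrm{TV}\{\bar u\}.\tag{1.4}$$

**$L^1$ stability:**
$$\|S^\varepsilon_t\bar u-S^\varepsilon_t\bar v\|_{L^1}\le L\,\|\bar u-\bar v\|_{L^1},\tag{1.5}$$
$$\|S^\varepsilon_t\bar u-S^\varepsilon_s\bar u\|_{L^1}\le L'\big(|t-s|+|\sqrt{\varepsilon t}-\sqrt{\varepsilon s}|\big).\tag{1.6}$$

**Convergence:** *There is a semigroup $S$ such that $\|S^\varepsilon_t\bar u-S_t\bar u\|_{L^1}\to0$ as $\varepsilon\to0+$, and*
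$$\|S_t\bar u-S_s\bar v\|_{L^1}\le L\,\|\bar u-\bar v\|_{L^1}+L'\,|t-s|.\tag{1.7}$$

*If $A=Df$, each trajectory of $S$ is a weak solution of (1.2) whose shocks satisfy the Liu condition. If (H) also holds, it is the limit of the Glimm and front tracking approximations.*

The proof is related to earlier work as follows.

**1.** The general strategy is that of [BiB]: reduce the system to scalar equations with integrable sources, and obtain stability from the linearized equation by a homotopy. The transversal estimate (5.5) is a variant of the one in [BiB1]. The Wronskian bound (5.10) is the area estimate of [BiB2]. Lemmas 5.2 and 7.1 have counterparts in Sections 7 and 12 of [BiB]. The passage from Riemann data to general data follows the idea of [B1]. All of these are proved below.

**2.** Decoupling a linear ODE by a Riccati equation is classical in the theory of exponential dichotomies [Co]. In the spectral analysis of a given shock profile it is known as the tracking lemma [MZ], [PZ]. I have not found in the literature its use along an arbitrary time dependent BV solution, nor the off-diagonal estimate (5.6), nor the finite length argument of Section 8.

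**3.** Apart from textbook facts, the only quoted result is the uniqueness theory for (1.2) under (H). It predates [BiB] and is stated in Section 10. As in [BiB], it is needed only for the last sentence of Theorem 1.

**Remark 1.1.** The paper [BiB] also describes the limit of a Riemann problem explicitly; see also [Bi]. That description is not part of Theorem 1. It is neither used nor recovered here.

Section 2 contains short time estimates. Sections 3 to 6 prove (1.4)–(1.6), and Sections 7 to 9 prove convergence. Section 10 treats conservation laws.

## 2 - Parabolic estimates

Fix $u^*\in K$. The letter $C$ and the symbol $O(\cdot)$ refer to constants depending only on $A$ and $K$. In particular, they do not depend on the length of time intervals or on the small parameters $\rho,\delta_0$ below. The norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are taken in the space variables.

A linear change of the variable $u$ makes $A^*\doteq A(u^*)$ diagonal. This change and its inverse are bounded uniformly for $u^*\in K$. Passing from $u(t,x)$ to $u(kt,x)$ replaces $(A,\varepsilon)$ by $(kA,k\varepsilon)$. We can therefore assume
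$$A^*=\mathrm{diag}(\lambda_1^*,\dots,\lambda_n^*),\qquad \lambda^*_{i+1}-\lambda_i^*\ge4.\tag{2.1}$$
The substitution $u^\varepsilon(t,x)=u(t/\varepsilon,x/\varepsilon)$ preserves the total variation and reduces (1.1) to
$$u_t+A(u)u_x=u_{xx}.\tag{2.2}$$
The linearized equation is
$$z_t+A(u)z_x+\big(DA(u)\cdot z\big)u_x=z_{xx},\tag{2.3}$$
and $z=u_x$ is one of its solutions.

Solutions are defined by Duhamel's formula for the heat kernel $G$. On bounded time intervals we require that $u$ stay in a compact subset of the domain of $A$ and that $\sqrt t\,u_x$ be bounded. A *weight* is a positive function $m$ such that $m(x)\le e^{|x-y|}m(y)$ for all $x,y$.

**Lemma 2.1.** *There exist $\rho,\hat t>0$ such that, if $\|\bar u-u^*\|_\infty\le\rho$, then (2.2) has a unique solution on $[0,\hat t]$. It depends smoothly on $\bar u\in L^\infty$ and satisfies*
$$\|u(t)-u^*\|_\infty+\sqrt t\,\|u_x(t)\|_\infty\le C\|\bar u-u^*\|_\infty.\tag{2.4}$$
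*If $m$ is a weight and $z$ solves (2.3) with $mz(0)\in L^1$, then*
$$\|mz(t)\|_1+\sqrt t\,\|mz_x(t)\|_1\le C\|mz(0)\|_1.\tag{2.5}$$
*This includes $z=u_x$, with $\|mz(0)\|_1$ read as $\int m\,d|\bar u_x|$. For $t$ bounded away from zero, all derivatives of $u$ are bounded, and all derivatives of $z$ are bounded in $L^1(m\,dx)$.*

**Proof.** For $X=L^\infty$ or $X=L^1(m\,dx)$, and $\hat t\le1$, set
$$|||p|||_X\doteq\sup_{0<t\le\hat t}\big(\|p(t)\|_X+\sqrt t\,\|p_x(t)\|_X\big).$$
For $t\le1$ we have $\int e^{|x|}(G+\sqrt t\,|G_x|)\,dx\le C$. Also $\int_0^t(s(t-s))^{-1/2}ds=\pi$. Hence a solution of $p_t-p_{xx}=q$ satisfies
$$|||p|||_X\le C\|p(0)\|_X+C\sqrt{\hat t}\,\sup_{0<t\le\hat t}\sqrt t\,\|q(t)\|_X.\tag{2.6}$$
Take $X=L^\infty$, $p=u-u^*$ and $q=-A(u)u_x$. For small $\rho$ and $\hat t$, the Picard map is a contraction of a small ball, and it is smooth in $(u,\bar u)$. This gives existence, uniqueness, smooth dependence and (2.4).

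For (2.3) we have $q=-A(u)z_x-(DA(u)\cdot z)u_x$, so that $\sqrt t\,\|q\|_X\le C|||z|||_X$ by (2.4). For small $\hat t$ the Picard iteration contracts in each of the spaces $X$, which proves (2.5). If $\bar u\in BV$, the same bound applies to the $x$-derivatives of the Picard iterates for $u$, and passes to the limit. For higher derivatives, differentiate the equations and apply (2.6) inductively, starting from positive times. ∎

The lemma remains true if $\rho$ is decreased. For BV data, Duhamel's formula also gives $\|u(t)-\bar u\|_1\le C\sqrt t\;\mathrm{TV}\{\bar u\}$ on $[0,\hat t]$. In particular, $u(t,-\infty)$ does not change in time.

## 3 - A diagonalizing frame

In Sections 3 to 5, $u$ is a solution of (2.2) on $[0,T]$ with BV data and $|u-u^*|\le\rho$. We work on the strip $[\hat t,T]\times\mathbb R$. There $|u_x|\le C$, by (2.4) applied on $[t-\hat t,t]$. We set
$$\omega(s)\doteq e^{-|s|}$$
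and write $*$ for convolution in space.

**Lemma 3.1.** *If $\rho$ is small, there are smooth matrices $R$ and $\Lambda=\mathrm{diag}(\Lambda_1,\dots,\Lambda_n)$, with bounded derivatives, such that*
$$R_x=A(u)R-R\Lambda,\qquad |R-I|+|\Lambda-A^*|\le C\rho.\tag{3.1}$$
*The diagonal entries of $R$ equal $1$. At time $t$, both matrices depend only on $u(t,\cdot)$. For every vector field $\partial=a\,\partial_x+b\,\partial_t$ with constant coefficients,*
$$|\partial R|\le C\,\omega*|\partial u|,\qquad |\partial\Lambda|+|\partial R_x|\le C\big(|\partial u|+\omega*|\partial u|\big),\tag{3.2}$$
*where $C$ does not depend on $a,b$.*

**Proof. 1.** Let $E\doteq A(u)-A^*$. We seek the $i$-th column of $R$ in the form $R_i=e_i+q$, with $q_i=0$. The $i$-th component of the equation $R_{i,x}=(A(u)-\Lambda_i)R_i$ reads
$$\Lambda_i=\lambda_i^*+(ER_i)_i.\tag{3.3}$$
The other components then become
$$q_{j,x}-(\lambda_j^*-\lambda_i^*)q_j=(ER_i)_j-(ER_i)_i\,q_j,\qquad j\ne i.$$
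By (2.1), the operator on the left has a fundamental solution $k_j$ with $|k_j(s)|\le k(s)\doteq e^{-4|s|}$. It thus suffices to solve
$$q_j=k_j*\Big[\big(E(e_i+q)\big)_j-\big(E(e_i+q)\big)_i\,q_j\Big],\qquad j\ne i.\tag{3.4}$$
Since $|E|\le C\rho$, the right side is a contraction on the unit ball of the space $C_b(\mathbb R)$ of bounded continuous functions. Its fixed point satisfies $|q|\le C\rho$, which gives (3.1).

**2.** The map in (3.4) is polynomial in $(E,q)$, so the fixed point depends smoothly on $E\in C_b$. This dependence commutes with translations. Since $(t,\xi)\mapsto E(t,\cdot+\xi)$ is smooth with values in $C_b$, the function $q$ is smooth in $(t,x)$, with bounded derivatives.

**3.** Applying $\partial$ to (3.4) gives
$$|\partial q|\le C\,k*\big(|\partial u|+\rho\,|\partial q|\big).\tag{3.5}$$
Convolve with $\omega$ and use $\omega*k\le\omega$. For small $\rho$ the last term is absorbed, leaving $\omega*|\partial q|\le C\,\omega*|\partial u|$. Inserting this in (3.5) and using $k\le\omega$, we obtain the first bound in (3.2). The second follows by applying $\partial$ to (3.3) and to the equation in (3.1). ∎

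From now on $\rho$ is so small that $|R^{-1}|\le2$ and $|\Lambda_i-\lambda_i^*|\le1/2$. By (3.2), $|R_x|+|\Lambda_x|\le C$.

**Remark 3.2.** A travelling profile satisfies $U''=(A(U)-\sigma)U'$. The direction of $U'$ therefore obeys the same equation as a column of $R$, and the speed $\sigma$ affects only the length of $U'$. This is why the frame can follow viscous shocks without any choice of speeds.

## 4 - Evolution of the components

Let $z$ solve (2.3), with $z(0)\in L^1$ or $z=u_x$. Define the vectors $h,g,v,w$ by
$$z=Rh,\quad g=h_x-\Lambda h,\qquad\quad u_x=Rv,\quad w=v_x-\Lambda v.\tag{4.1}$$
When $z=u_x$ we have $(h,g)=(v,w)$. By (3.1) and (2.2),
$$z_x-A(u)z=Rg,\qquad u_t=Rw.\tag{4.2}$$
Introduce the scalar operators
$$\mathcal L_i\,p\doteq p_t+(\Lambda_ip)_x-p_{xx},$$
and the source terms
$$\phi_i\doteq\mathcal L_ih_i,\qquad \psi_i\doteq\mathcal L_ig_i.$$
Equation (2.3) can be written as
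$$z_t=\big(z_x-A(u)z\big)_x+B(u_x,z),\qquad B(p,q)\doteq(DA(u)\cdot p)\,q-(DA(u)\cdot q)\,p.$$
In other words, $(Rh)_t=(Rg)_x+B(u_x,z)$. Since $\phi=h_t-g_x$, this gives
$$R\phi=R_xg-R_th+B(u_x,z).\tag{4.3}$$
Moreover $g_t=(\partial_x-\Lambda)(g_x+\phi)-\Lambda_th$, and hence
$$\psi=\Lambda_xg-\Lambda_th+\phi_x-\Lambda\phi.\tag{4.4}$$
We estimate these sources in terms of the two-point functions
$$F_{ij}(t,x,y)\doteq g_i(t,x)\,v_j(t,y)-h_i(t,x)\,w_j(t,y).\tag{4.5}$$
Below, $\nabla=(\partial_x,\partial_y)$. For any bounded smooth $F$, integrating $\partial_y(e^{x-y}F)$ over $y>x$ gives the trace inequality
$$|F(t,x,x)|\le\int\omega(x-y)\big(|F|+|\nabla F|\big)\,dy.\tag{4.6}$$

**Lemma 4.1.** *At every point $(t,x)$ of the strip,*
$$|\phi|+|\psi|\le C\sum_{i,j}\int\omega(x-y)\big(|F_{ij}|+|\nabla F_{ij}|\big)\,dy+C\sum_{i\ne j}\big(|h_i|+|g_i|\big)\big(|v_j|+|w_j|\big).\tag{4.7}$$

**Proof.** By (4.4) and the bounds on $R^{-1}$, $R_x$ and $\Lambda$, it suffices to estimate $R\phi$, $(R\phi)_x$ and $\Lambda_xg-\Lambda_th$.

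**1.** Fix $(t,x)$. Freezing the coefficients at this point, define the constant vector fields
$$\partial_i\doteq g_i(t,x)\,\partial_x-h_i(t,x)\,\partial_t,\qquad \partial_i'\doteq g_{i,x}(t,x)\,\partial_x-h_{i,x}(t,x)\,\partial_t.$$
At the point $(t,x)$ we have
$$R_xg-R_th=\sum_i\partial_iR_i,\qquad (R_xg-R_th)_x=\sum_i\big(\partial_iR_{i,x}+\partial_i'R_i\big),\qquad (\Lambda_xg-\Lambda_th)_i=\partial_i\Lambda_i.$$
Since $u_x=Rv$ and $u_t=Rw$, for every $y$ we have
$$(\partial_iu)(t,y)=\sum_jF_{ij}(t,x,y)\,R_j(t,y),\qquad (\partial'_iu)(t,y)=\sum_j\partial_xF_{ij}(t,x,y)\,R_j(t,y).$$
By (3.2) and (4.6), the three quantities above are bounded by the first sum in (4.7).

**2.** The form $B$ is antisymmetric, so
$$B(u_x,z)=\sum_{i\ne j}h_iv_j\,B(R_j,R_i).$$
The coefficients $B(R_j,R_i)$ and their $x$-derivatives are bounded by $C$. Since $h_{i,x}=g_i+\Lambda_ih_i$ and $v_{j,x}=w_j+\Lambda_jv_j$, both $B(u_x,z)$ and its $x$-derivative are bounded by the second sum in (4.7). ∎

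## 5 - Wave interactions

In this section $p,q$ are smooth scalar functions on the strip, with all derivatives bounded in $L^1(\mathbb R)$. By Lemmas 2.1 and 3.1, the components in (4.1) are of this kind. We write $(p\otimes q)(t,x,y)=p(t,x)q(t,y)$, and $F$ denotes a finite sum of such products. Time integrals run over $[\hat t,T]$.

Define
$$[p]_i\doteq\|p(\hat t)\|_1+\iint|\mathcal L_ip|\,dx\,dt.$$
Kato's inequality $\mathcal L_i|p|\le|\mathcal L_ip|$ holds in the sense of distributions. Integrating it gives
$$\|p(t)\|_1\le[p]_i,\qquad t\in[\hat t,T].\tag{5.1}$$
In two space variables, set
$$\mathcal L_{ij}F\doteq F_t+\big(\Lambda_i(t,x)F\big)_x+\big(\Lambda_j(t,y)F\big)_y-\Delta F,\qquad [F]_{ij}\doteq\|F(\hat t)\|_1+\iiint|\mathcal L_{ij}F|.$$
Since $\mathcal L_{ij}(p\otimes q)=\mathcal L_ip\otimes q+p\otimes\mathcal L_jq$, the bound (5.1) yields
$$[p\otimes q]_{ij}\le2\,[p]_i\,[q]_j.\tag{5.2}$$
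The quantities to be estimated are
$$\|F\|_\omega\doteq\iiint\omega(x-y)\,|F|\,dx\,dy\,dt,\qquad \langle F\rangle\doteq\|F\|_\omega+\|\nabla F\|_\omega.\tag{5.3}$$

Let $\zeta\ge0$ be a bounded function on $\mathbb R$ with $\zeta'\in BV$. Testing Kato's inequality $\mathcal L_{ij}|F|\le|\mathcal L_{ij}F|$ with $\zeta(x-y)$, we find
$$-\iiint\Big(2\zeta''(x-y)+\big(\Lambda_i(t,x)-\Lambda_j(t,y)\big)\zeta'(x-y)\Big)|F|\ \le\ \|\zeta\|_\infty\,[F]_{ij}.\tag{5.4}$$
Point masses in $\zeta''$ are allowed. Indeed, one can mollify $\zeta$ and use the continuity of $s\mapsto\iint|F(t,y+s,y)|\,dy\,dt$.

**Lemma 5.1.** *If $i\ne j$, then*
$$\|F\|_\omega\le2\,[F]_{ij}.\tag{5.5}$$
*For every $i$ and every $k\ge1$,*
$$k^2\iiint e^{-k|x-y|}|F|\ \le\ [F]_{ii}+4k\iint|F(t,x,x)|\,dx\,dt.\tag{5.6}$$

**Proof.** If $i>j$, then $\Lambda_i(t,x)-\Lambda_j(t,y)\ge3$. Take $\zeta(s)=\int_s^\infty\omega$, so that $0\le\zeta\le2$, $\zeta'=-\omega$ and $|\zeta''|\le\omega$. The bracket in (5.4) is at most $-\omega$, which proves (5.5). If $i<j$, use $\zeta(-s)$.

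If $i=j$, then $|\Lambda_i(t,x)-\Lambda_i(t,y)|\le1$. Take $\zeta(s)=1-e^{-k|s|}$. Then $\zeta''$ equals $-k^2e^{-k|s|}$ plus a mass $2k$ at the origin. The bracket is thus at most $(k-2k^2)e^{-k|s|}\le-k^2e^{-k|s|}$, plus a mass $4k$ at the origin. This proves (5.6). ∎

One derivative is gained by parabolic smoothing.

**Lemma 5.2.** *For all $i,j$,*
$$\langle F\rangle\le C\big([F]_{ij}+\|F\|_\omega\big).\tag{5.7}$$

**Proof.** For $M>0$, set $H\doteq F_t-\Delta F+MF$. Since $|\Lambda|+|\Lambda_x|\le C$,
$$|H|\le|\mathcal L_{ij}F|+(M+C)|F|+C|\nabla F|.$$
The fundamental solution of $\partial_t-\Delta+M$ is $\Gamma=e^{-Mt}G(t,x)G(t,y)$. It satisfies
$$\kappa_M\doteq\int_0^\infty\!\!\iint e^{|x-y|}|\nabla\Gamma|\ \le\ C\int_0^\infty t^{-1/2}e^{(C-M)t}\,dt\ \to\ 0\qquad\text{as }M\to\infty.$$
Since $\omega$ is a weight, Duhamel's formula and Young's inequality give
$$\|\nabla F\|_\omega\le\kappa_M\big(\|F(\hat t)\|_1+\|H\|_\omega\big)\le\kappa_M\big([F]_{ij}+(M+C)\|F\|_\omega+C\|\nabla F\|_\omega\big).$$
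Fix $M$ so that $C\kappa_M\le1/2$. The last term is finite and can be absorbed. ∎

We now measure a solution of (2.3) by
$$N(z)\doteq\sum_i\big([h_i]_i+[g_i]_i\big).$$
In particular, $N(u_x)=\sum_i([v_i]_i+[w_i]_i)$.

**Proposition 5.3.** *The source terms satisfy*
$$\iint\big(|\phi|+|\psi|\big)\,dx\,dt\le C\,N(z)\,N(u_x).\tag{5.8}$$

**Proof.** We integrate (4.7) over the strip.

**1. (Different families)** By (5.2), (5.5) and (5.7),
$$\langle p\otimes q\rangle\le C\,[p]_i\,[q]_j\qquad\text{if } i\ne j.\tag{5.9}$$
Take $p\in\{h_i,g_i\}$ and $q\in\{v_j,w_j\}$. This controls the terms $F_{ij}$ with $i\ne j$. By (4.6), it also controls the second sum in (4.7).

**2. (Same family, on the diagonal)** Let $D\doteq h_i\otimes v_i-v_i\otimes h_i$. Then $D(t,y,y)=0$, while (4.1) gives
$$D_x(t,y,y)=h_{i,x}v_i-v_{i,x}h_i=g_iv_i-h_iw_i=F_{ii}(t,y,y).$$
Hence $k^2\int e^{-k|x-y|}|D|\,dx\to2|F_{ii}(t,y,y)|$ as $k\to\infty$. Apply (5.6) to $D$, for which the last term vanishes. Fatou's lemma and (5.2) yield
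$$2\iint|F_{ii}(t,y,y)|\,dy\,dt\le[D]_{ii}\le4\,[h_i]_i\,[v_i]_i.\tag{5.10}$$

**3. (Same family, off the diagonal)** By (5.2), $[F_{ii}]_{ii}\le2N(z)N(u_x)$. Apply (5.6) to $F_{ii}$ with $k=1$, and use (5.10). This gives $\|F_{ii}\|_\omega\le CN(z)N(u_x)$. By (5.7), $\langle F_{ii}\rangle$ satisfies a bound of the same form. ∎

## 6 - Proof of the BV and stability estimates

For $\delta>0$, consider the convex set
$$\mathcal U_\delta\doteq\big\{\bar u\,;\ \|\bar u-u^*\|_\infty<\delta,\ \ \mathrm{TV}\{\bar u\}<\delta\big\}.$$
It contains all data satisfying (1.3) with $\bar u(-\infty)=u^*$.

**Proposition 6.1.** *There exists $\delta_0>0$ such that, for $\bar u\in\mathcal U_{\delta_0}$, the solution of (2.2) is global and satisfies $|u-u^*|\le\rho$. For every $T\ge\hat t$ and every solution $z$ of (2.3) with $z(0)\in L^1$,*
$$N(u_x)\le C\,\mathrm{TV}\{\bar u\},\qquad N(z)\le C\,\|z(0)\|_1.\tag{6.1}$$

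**Proof.** Let $T^*$ be the supremum of the times up to which $u$ exists and satisfies $|u-u^*|\le\rho$. For small $\delta_0$, two applications of Lemma 2.1 give $T^*\ge2\hat t$.

Let $\hat t\le T<T^*$ and $\eta\doteq\mathrm{TV}\{\bar u\}$. We estimate the initial terms in $N$ by (2.5), and the sources by (5.8). For a constant $C_1$ depending only on $A$ and $K$, this gives
$$N(z)\le C_1\|z(0)\|_1+C_1N(z)N(u_x),\qquad N(u_x)\le C_1\eta+C_1N(u_x)^2.$$
The quantity $N(u_x)$ is continuous in $T$, and is at most $C_1\eta$ when $T=\hat t$. If $4C_1^2\delta_0<1$, the second inequality forces $N(u_x)\le2C_1\eta$ for all $T<T^*$. The first then gives $N(z)\le2C_1\|z(0)\|_1$.

By (2.5) and (5.1), $\|u_x(t)\|_1\le C\eta$ for all $t<T^*$. Since $u(t,-\infty)$ is constant, it follows that $|u-u^*|\le C\delta_0$. Suppose $T^*$ is finite. For small $\delta_0$, Lemma 2.1 applied at time $T^*-\hat t/2$ continues the solution beyond $T^*$ with $|u-u^*|\le\rho$. This is a contradiction, so $T^*=\infty$. ∎

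By (2.5), (5.1) and (6.1), for all $t>0$ we have
$$\|u_x(t)\|_1\le C_0\,\mathrm{TV}\{\bar u\},\qquad \|z(t)\|_1\le L\,\|z(0)\|_1,\tag{6.2}$$
with constants $C_0,L\ge1$. The first bound is (1.4).

Given $\bar u,\bar v\in\mathcal U_{\delta_0}$, let $u^\theta$ be the solution with data $\theta\bar u+(1-\theta)\bar v$. Then $z^\theta\doteq\partial_\theta u^\theta$ solves (2.3) along $u^\theta$, and
$$u^1(t)-u^0(t)=\int_0^1z^\theta(t)\,d\theta,\qquad z^\theta(0)=\bar u-\bar v.\tag{6.3}$$
The second bound in (6.2) gives (1.5) for $\varepsilon=1$, and then for all $\varepsilon$ by scaling. If $\bar u(-\infty)\ne\bar v(-\infty)$, the right side of (1.5) is infinite.

Finally, $\|u_t(t)\|_1\le C(1+t^{-1/2})\,\mathrm{TV}\{\bar u\}$. This follows from (2.5) when $t\le\hat t$, and from $u_t=Rw$, (5.1) and (6.1) when $t\ge\hat t$. Integrating in time and rescaling, we obtain
$$\|S^\varepsilon_t\bar u-S^\varepsilon_s\bar u\|_1\le C\,\mathrm{TV}\{\bar u\}\,\big(|t-s|+|\sqrt{\varepsilon t}-\sqrt{\varepsilon s}|\big).\tag{6.4}$$
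Thus (1.4)–(1.6) hold on $\mathcal U_{\delta_0}$.

## 7 - Propagation speed

Let $\bar u\in\mathcal U_{\delta_0}$. Iterating (2.5) over time steps of length $\hat t$, we find a constant $\beta>0$ such that, for every weight $m$,
$$\|mz(t)\|_1+\min\{1,\sqrt t\}\,\|mz_x(t)\|_1\le Ce^{\beta t}\,\|mz(0)\|_1,\qquad t>0.\tag{7.1}$$
Set $\delta_1\doteq\delta_0/6$.

**Lemma 7.1.** *If $\bar u,\bar v\in\mathcal U_{\delta_1}$ and $-\infty\le a<b\le\infty$, then*
$$\int_a^b|S^\varepsilon_t\bar u-S^\varepsilon_t\bar v|\,dx\le L\int_{a-\beta t}^{b+\beta t}|\bar u-\bar v|\,dx+C\varepsilon.\tag{7.2}$$

**Proof.** By scaling we can take $\varepsilon=1$. Let $\bar w$ equal $\bar v$ on $]a-\beta t,\,b+\beta t[$ and $\bar u$ elsewhere. Then $\bar w\in\mathcal U_{\delta_0}$. By (1.5), $\|S^1_t\bar u-S^1_t\bar w\|_1$ is bounded by the first term on the right of (7.2).

For the weight $m(x)=\exp(-\mathrm{dist}(x,\,]a,b[\,))$ we have $\|m(\bar w-\bar v)\|_1\le Ce^{-\beta t}$. Hence (6.3) and (7.1) give $\int_a^b|S^1_t\bar w-S^1_t\bar v|\,dx\le C$. ∎

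For an open interval $J$, we denote by $\bar u^J$ the function equal to $\bar u$ on $J$, extended outside $J$ by its one-sided limits at the endpoints. If $\bar u\in\mathcal U_{\delta_1}$, then $\bar u^J\in\mathcal U_{\delta_1}$ and $\mathrm{TV}\{\bar u^J\}=\mathrm{TV}\{\bar u;J\}$.

## 8 - Riemann data

From now on, convergence in $L^1$ means that the $L^1$ norm of the difference tends to zero. The functions themselves need not be integrable.

**Lemma 8.1.** *Let $\bar u\in\mathcal U_{\delta_0}$ be constant on $x<0$ and on $x>0$, and let $u$ be the corresponding solution of (2.2). Then $\Theta(t)\doteq\|tu_t+xu_x\|_1$ satisfies*
$$\lim_{t\to\infty}\frac{\Theta(t)}t=0,\qquad \int_{\hat t}^\infty\frac{\Theta(t)}{t^2}\,dt<\infty.\tag{8.1}$$
*For every $t\ge0$, $S^\varepsilon_t\bar u$ converges in $L^1$ as $\varepsilon\to0$.*

**Proof. 1.** Take $z=u_x$, so that $\phi_i=\mathcal L_iv_i$ and $\psi_i=\mathcal L_iw_i$. We have $tu_t+xu_x=Rp$, where $p\doteq tw+xv$. Using $w_i+\Lambda_iv_i=v_{i,x}$, we compute
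$$\mathcal L_ip_i=w_i+\Lambda_iv_i-2v_{i,x}+t\psi_i+x\phi_i=-v_{i,x}+t\psi_i+x\phi_i.\tag{8.2}$$
Lemma 2.1 with $m=e^{|x|}$ shows that $p$ and its derivatives are integrable in $x$.

By (3.2), $|R_t|\le C\|u_t\|_1\le C$. Since $B(u_x,u_x)=0$, formula (4.3) gives $|\phi|\le C(|u_x|+|u_{xx}|)$. Hence $\|e^{|x|}\phi(t)\|_1\le Ce^{\beta t}$, by (7.1). For $|x|\ge4\beta t$ we have $|x|\le e^{|x|/2}\le e^{|x|-2\beta t}$, and therefore
$$\|x\phi(t)\|_1\le4\beta t\,\|\phi(t)\|_1+Ce^{-\beta t}.$$
Together with (6.1), this shows that
$$\gamma(t)\doteq t^{-1}\|t\psi+x\phi\|_1\quad\text{is integrable on }[\hat t,\infty[\,.$$

**2.** We handle the term $v_{i,x}$ in (8.2) by duality. Fix $T>\hat t$. Let $\chi$ be the bounded solution on $[\hat t,T]$ of the backward problem
$$\chi_t+\Lambda_i\chi_x+\chi_{xx}=0,\qquad \chi(T)\in C_c^\infty,\quad|\chi(T)|\le1.$$
The maximum principle gives $|\chi|\le1$. Moreover
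$$(\partial_t+\Lambda_i\partial_x+\partial_x^2)(1-\chi^2)=-2\chi_x^2.$$
Testing $\mathcal L_i|v_i|\le|\phi_i|$ with $1-\chi^2$, we obtain $2\iint|v_i|\,\chi_x^2\le[v_i]_i$. By the Cauchy–Schwarz inequality, (5.1) and (6.1),
$$\iint|v_i\chi_x|\le\Big(\iint|v_i|\Big)^{1/2}\Big(\iint|v_i|\,\chi_x^2\Big)^{1/2}\le C\sqrt T.$$
On the other hand, testing (8.2) with $\chi$ gives
$$\int p_i\chi\,dx\,\Big|_{t=\hat t}^{t=T}=\iint\big(v_i\chi_x+(t\psi_i+x\phi_i)\chi\big)\,dx\,dt.$$
Taking the supremum over $\chi(T)$ and summing over $i$, we conclude that
$$\Theta(T)\le C\sqrt T+C\int_{\hat t}^Tt\,\gamma(t)\,dt.$$
The first claim in (8.1) follows by dominated convergence. The second follows from
$$\int_{\hat t}^\infty T^{-2}\int_{\hat t}^Tt\,\gamma(t)\,dt\,dT=\int_{\hat t}^\infty\gamma(t)\,dt<\infty.$$

**3.** Set $\tilde u(t,y)\doteq u(t,ty)$. Then $\|\tilde u_t(t)\|_1=\Theta(t)/t^2$, so $\tilde u(t)$ converges in $L^1$ as $t\to\infty$. For $t>0$ we have $(S^\varepsilon_t\bar u)(x)=\tilde u(t/\varepsilon,\,x/t)$, which proves the last assertion. ∎

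## 9 - The vanishing viscosity limit

For $\bar w\in\mathcal U_{\delta_1}$ and $s>0$, define
$$d(\bar w,s)\doteq\limsup_{\varepsilon,\varepsilon'\to0}\|S^\varepsilon_s\bar w-S^{\varepsilon'}_s\bar w\|_1.$$
By (1.6), $d(\bar w,s)\le2L's$. Following [B1], we improve this bound by comparing with Riemann problems near large jumps, and with linear problems elsewhere.

**Lemma 9.1.** *For every $\bar w\in\mathcal U_{\delta_1}$, one has $d(\bar w,s)=o(s)$ as $s\to0+$.*

**Proof.** Given $\eta>0$, choose $-\infty=x_0<x_1<\dots<x_{\nu+1}=\infty$ so that the variation $\eta_k$ of $\bar w$ on each $J_k\doteq\,]x_k,x_{k+1}[$ is at most $\eta$. Let $s$ be small.

**1.** Consider the interval $|x-x_k|\le\beta s$, where $1\le k\le\nu$. Replace $\bar w$ by the Riemann data with states $\bar w(x_k\pm)$ and jump at $x_k$. By (7.2), this changes $S^\varepsilon_s\bar w$ on the interval by at most $o(s)+C\varepsilon$ in $L^1$. By Lemma 8.1, these intervals contribute $o(s)$ to $d(\bar w,s)$.

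**2.** On $]x_k+\beta s,\,x_{k+1}-\beta s[$ we can replace $\bar w$ by $\bar w^{J_k}$, at a cost $C\varepsilon$. Let $u^\varepsilon(t)\doteq S^\varepsilon_t\bar w^{J_k}$ and $\hat A\doteq A(\bar w^{J_k}(-\infty))$. Then
$$u^\varepsilon_t+\hat Au^\varepsilon_x-\varepsilon u^\varepsilon_{xx}=\big(\hat A-A(u^\varepsilon)\big)u^\varepsilon_x.$$
By (1.4), the right side has $L^1$ norm at most $C\eta_k^2$. In an eigenbasis of $\hat A$, the homogeneous equation is solved by translations and Gaussian convolutions. Duhamel's formula therefore gives
$$\big\|u^\varepsilon(s)-e^{-s\hat A\partial_x}\bar w^{J_k}\big\|_1\le Cs\,\eta_k^2+C\sqrt{\varepsilon s}.$$
The comparison function on the left does not depend on $\varepsilon$.

Summing over $k$, we obtain $d(\bar w,s)\le o(s)+Cs\,\eta\,\mathrm{TV}\{\bar w\}$. Since $\eta$ is arbitrary, the lemma follows. ∎

**Proof of the convergence in Theorem 1.** Let $\bar u\in\mathcal U_\delta$, with $\delta\le\delta_1/(1+C_0^2)$. By (1.4), every function to which $S^\varepsilon$ is applied below lies in $\mathcal U_{\delta_1}$.

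**1. (A convergent subsequence)** By (1.4), (1.6) and Helly's theorem, there is a sequence $\varepsilon_k\to0$ such that $S^{\varepsilon_k}_t\bar u\to u(t)$ in $L^1_{\rm loc}$ for every $t\ge0$. Let $J=\,]r,\infty[$. Comparing $\bar u$ with $\bar u^J$ by (7.2), and using (6.4), we find
$$\int_{r+\beta t}^\infty|S^\varepsilon_t\bar u-\bar u|\,dx\le C\varepsilon+C\big(t+\sqrt{\varepsilon t}\big)\,\mathrm{TV}\{\bar u;J\}.$$
The last factor tends to zero as $r\to\infty$. A symmetric bound holds near $-\infty$. Hence $S^{\varepsilon_k}_t\bar u\to u(t)$ in $L^1$. By (1.5), it follows that
$$u(t+s)=\lim_{k\to\infty}S^{\varepsilon_k}_su(t).\tag{9.1}$$

**2. (The whole family)** Fix $T>0$ and set
$$\mathcal E(t)\doteq\limsup_{\varepsilon\to0}\|S^\varepsilon_{T-t}u(t)-u(T)\|_1,\qquad 0\le t\le T.$$
By (1.5) and (9.1),
$$|\mathcal E(t+s)-\mathcal E(t)|\le L\limsup_{\varepsilon\to0}\|S^\varepsilon_su(t)-u(t+s)\|_1\le L\,d(u(t),s).$$
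Thus $\mathcal E$ is Lipschitz continuous. By Lemma 9.1, its right derivative vanishes everywhere. Hence $\mathcal E(0)=\mathcal E(T)=0$, which means that $S^\varepsilon_T\bar u\to u(T)$ as $\varepsilon\to0$.

**3. (Semigroup property)** Define $S_t\doteq\lim_{\varepsilon\to0}S^\varepsilon_t$. By (1.5),
$$\|S^\varepsilon_sS_t\bar u-S^\varepsilon_{s+t}\bar u\|_1\le L\,\|S_t\bar u-S^\varepsilon_t\bar u\|_1\to0.$$
So the limit $S_s$ also exists at $S_t\bar u$, and $S_sS_t\bar u=S_{s+t}\bar u$. Therefore $S$ is a semigroup on the union of the trajectories starting from data (1.3). Letting $\varepsilon\to0$ in (1.5) and (1.6) gives (1.7). ∎

## 10 - Systems in conservation form

Assume $A=Df$, and let $u(t)=S_t\bar u$. For every smooth test function $\varphi$ with compact support in $t>0$, the viscous solutions satisfy
$$\iint\big(u^\varepsilon\varphi_t+f(u^\varepsilon)\varphi_x+\varepsilon u^\varepsilon\varphi_{xx}\big)\,dx\,dt=0.$$
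Letting $\varepsilon\to0$ and recalling (1.7), we see that $u$ is a weak solution of (1.2).

A point $(\tau,\xi)$ with $\tau>0$ is an *approximate jump* if the functions $u^r(t,x)\doteq u(\tau+rt,\,\xi+rx)$ converge in $L^1_{\rm loc}(\mathbb R^2)$, as $r\to0+$, to
$$U(t,x)=\begin{cases}u^-&\text{if }x<\lambda t,\\ u^+&\text{if }x>\lambda t,\end{cases}\qquad u^-\ne u^+.$$
Then $U$ is also a weak solution, so it satisfies the Rankine–Hugoniot equations. Hence $u^+$ lies on the $i$-th shock curve $H$ through $u^-$, for some $i$. We parametrize this curve by $s=(H-u^-)_i$. On the range of interest,
$$f(H(s))-f(u^-)=\sigma(s)\big(H(s)-u^-\big),\qquad H(s)-u^-=s\big(e_i+O(\rho)\big),\qquad \sigma(s)=\lambda_i^*+O(\rho).$$
Let $u^+=H(\bar s)$, so that $\lambda=\sigma(\bar s)$. The *Liu condition* [L] is
$$\sigma(s)\ge\lambda\qquad\text{for all $s$ between $0$ and $\bar s$}.\tag{10.1}$$
Its relation to viscous profiles is classical [MP]. The following argument needs only an approximate profile.

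**Lemma 10.1.** *If $\rho$ is small, (10.1) holds at every approximate jump of $u$.*

**Proof. 1. (Reduction to Riemann data)** The functions $u^r$ are uniformly Lipschitz in time for the $L^1$ distance. Hence $u^r(t)\to U(t)$ in $L^1_{\rm loc}$ for every $t$. By scaling, $u^r(t)=\lim_{\varepsilon\to0}S^\varepsilon_tu^r(0)$ for $t\ge0$.

Apply (7.2) to the data $u^r(0)$ and $U(0)$. Let $\varepsilon\to0$, using Lemma 8.1, and then let $r\to0$. This gives $\lim_{\varepsilon\to0}S^\varepsilon_tU(0)=U(t)$. In terms of the solution $V$ of (2.2) with data $U(0)$, we have shown that
$$\|V(t)-U(t)\|_1=o(t)\qquad\text{as }t\to\infty.$$

**2. (An approximate profile)** Let $\ell\doteq\sqrt{t\,(1+\|V(t)-U(t)\|_1)}$, so that $\ell=o(t)$. The averages of $|V-U|+|V_x|$ over $[\lambda t-\ell,\lambda t]$ and over $[\lambda t,\lambda t+\ell]$ tend to zero. We can thus choose $a=a(t)$ in the first interval and $b=b(t)$ in the second such that
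$$V(t,a)\to u^-,\qquad V(t,b)\to u^+,\qquad V_x(t,a)\to0,\qquad V_x(t,b)\to0.$$
By (8.1),
$$\int_a^b|V_t+\lambda V_x|\,dx\le\frac{\Theta(t)}t+\frac\ell t\,\|V_x\|_1\to0.\tag{10.2}$$
Set $\Phi(p)\doteq f(p)-f(u^-)-\lambda(p-u^-)$. Then $(V_x-\Phi(V))_x=V_t+\lambda V_x$. Hence $V_x=\Phi(V)+o(1)$, uniformly on $[a,b]$.

Next, write $V_x=Rv$ and $V_t=Rw$ in the frame associated with $V$. We have
$$v_{j,x}-(\Lambda_j-\lambda)v_j=w_j+\lambda v_j,$$
and the right side tends to zero in $L^1([a,b])$ by (10.2). The coefficient $\Lambda_j-\lambda$ is negative for $j<i$ and positive for $j>i$. Integrating from $a$ in the first case and from $b$ in the second, we get $v_j=o(1)$ for all $j\ne i$. The $i$-th entry of $R_i$ equals $1$, so
$$\Phi(V)=(V_i)_x\,R_i+o(1)\qquad\text{uniformly on }[a,b].\tag{10.3}$$

**3. (Comparison with the shock curve)** Reversing the $i$-th coordinate if necessary, assume $\bar s>0$. If (10.1) fails, then $\sigma(s)<\lambda$ for some $0<s<\bar s$. In this case
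$$\Phi(H(s))=-\alpha'\big(e_i+O(\rho)\big),\qquad \alpha'\doteq(\lambda-\sigma(s))\,s>0.$$
For large $t$, let $x_0$ be the first point of $[a,b]$ where $V_i=u^-_i+s$. Then $\alpha\doteq(V_i)_x(t,x_0)\ge0$, and the vector $q\doteq V(t,x_0)-H(s)$ has $q_i=0$. By (10.3),
$$\big(A^*-\lambda_i^*I+O(\rho)\big)q=\Phi(V(t,x_0))-\Phi(H(s))=(\alpha+\alpha')\big(e_i+O(\rho)\big)+o(1).$$
The $i$-th component gives $\alpha+\alpha'\le C\rho\,|q|+o(1)$. By (2.1), the other components give $|q|\le C\rho\,(\alpha+\alpha')+o(1)$. For small $\rho$ we conclude that $\alpha'\le\alpha+\alpha'=o(1)$. This is impossible, since $\alpha'>0$ does not depend on $t$. ∎

For the last assertion of Theorem 1 we quote the following result. See [B1], [BLY] for the semigroup, [BG] for the uniqueness criterion, and [B2] for a complete account.

**Theorem 2.** *Assume (H). There is a domain $\mathcal D\subset u^*+L^1$, containing all functions in $u^*+L^1$ with sufficiently small total variation, on which front tracking approximations converge to a Lipschitz semigroup. Glimm approximations with uniformly distributed sampling converge to the same semigroup. An $L^1$-continuous weak solution $u:[0,T]\to\mathcal D$ of (1.2) is a trajectory of this semigroup if the following two conditions hold.*

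*(i) At each approximate jump, $\lambda_i(u^-)\ge\lambda\ge\lambda_i(u^+)$ for some $i$.*

*(ii) There are constants $C',\beta'$ such that the right continuous representative of $u$ satisfies, for all $x$ and all $0\le t<t+s\le T$,*
$$|u(t+s,x)-u(t,x)|\le C'\,\mathrm{TV}\big\{u(t);\,[x-\beta's,\,x+\beta's]\big\}.$$

**Completion of the proof of Theorem 1.** Both schemes have finite propagation speed, and so does $S$, by (7.2). Replacing $\bar u$ by $u^*=\bar u(-\infty)$ outside a large interval at most doubles its total variation. After decreasing $\delta$, we can therefore assume that $u(t)=S_t\bar u$ lies in $\mathcal D$ for all $t$.

Under (H), condition (10.1) implies (i). Indeed, in a genuinely nonlinear field it selects the half of the shock curve where the Lax inequalities hold. In a linearly degenerate field these inequalities hold as equalities.

To check (ii), let $J\doteq\,]x-2\beta s,\,x+2\beta s[$. By (7.2), on the interval $]x-\beta s,\,x+\beta s[$ the function $u(t+s)$ is the $L^1$ limit of $S^\varepsilon_s\big(u(t)^J\big)$. By (1.4) and the invariance of the limit at $-\infty$, all values of the latter function lie within $(1+C_0)\,\mathrm{TV}\{u(t);J\}$ of $u(t,x)$. Thus (ii) holds with $\beta'=2\beta$.

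Theorem 2 now identifies $u$ with the limit of the Glimm and front tracking approximations. ∎
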